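\documentclass[12pt]{amsart}

\title{On Finite Abelian Groups in the Homotopy Groups of Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{{\bf F}}

\begin{document}
\begin{abstract}
We prove that every finite abelian group is a subgroup of a stable homotopy
group of spheres, and that every finite power of the image of $J$ in a stem
$8k-1$ is a direct summand of some stable stem. The same statements follow for
the groups of exotic spheres.
\end{abstract}
\maketitle

\section{Introduction}
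This paper determines which groups occur as subgroups of the stable homotopy
groups of spheres in positive stems.

Let $\pi_t^S$ be the $t$-th stable stem. By Serre's theorem it is a finite
abelian group for $t>0$. Every finite cyclic group embeds in some $\pi_t^S$,
because it embeds in the image of the $J$-homomorphism \cite{A}. The image of
$J$ is cyclic, so it does not answer the question for other groups. Our main
result is that there is no restriction at all.

\begin{theorem}\label{main}
Let $A$ be a finite abelian group. Then there is a residue class of integers
$t\equiv 6\pmod 8$ such that $A$ is isomorphic to a subgroup of $\pi_t^S$ for
every positive $t$ in this class.
\end{theorem}

Here a residue class is a set of the form $t_0+D\Z$ with $D\geq1$. Thus the
stems which contain $A$ have positive lower density. The image of $J$ is zero
in all of the stems in the theorem.

Theorem \ref{main} is deduced from a splitting.

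\begin{notation}\label{mw}
Let $\nu_p$ be the $p$-adic valuation. For a positive even integer $w$, put
$a_2(w)=\nu_2(w)+2$. For an odd prime $p$, put $a_p(w)=\nu_p(w)+1$ if $p-1$
divides $w$, and $a_p(w)=0$ otherwise. Let
$$
m(w)=\prod_p p^{a_p(w)}.
$$
\end{notation}

By Adams and Quillen, $m(w)$ is the order of the image of $J$ in
$\pi^S_{2w-1}$. Its first values are $m(2)=24$, $m(4)=240$, $m(6)=504$ and
$m(8)=480$.

\begin{theorem}\label{split}
Let $k,N\geq1$. Then there is a residue class of integers $t\equiv6\pmod 8$
such that $(\Z/m(4k))^N$ is a direct summand of $\pi_t^S$ for every positive
$t$ in this class. Moreover, there is an integer $n_0$, independent of $t$,
such that it is a direct summand of $\pi_{n+t}(S^n)$ for all $n\geq n_0$.
\end{theorem}

One application is to the group $\Theta_t$ of oriented homotopy $t$-spheres.

\begin{corollary}\label{exotic}
Every finite abelian group embeds in $\Theta_t$, and in the mapping class group
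$\pi_0{\rm Diff}^+(S^{t-1})$, for a set of even $t$ of positive lower density.
\end{corollary}

The closest earlier work is Oka's. For $p\geq5$, he proved that the $p$-rank of
$\pi_t^S$ is unbounded \cite{O1}, and he constructed elements of higher order
in the $\beta$-family \cite{O2}. His proofs use explicit ring spectra at these
primes. See \cite{B} for a recent account of the size of the stable stems. Our
elements are also of $\beta$-type. They are built in the manner of Smith
\cite{S} and Oka and detected in the manner of Miller, Ravenel and Wilson
\cite{MRW}, with self-maps supplied by the periodicity theorem of Hopkins and
Smith \cite{HS}. The point here is that the periods of these self-maps need not
be known: each new family can be chosen to meet all of the earlier ones. This
allows us to treat every order and every multiplicity, to include the primes
$2$ and $3$, to handle several primes in one stem, and to split the resulting
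subgroup off.

We do not prove that an arbitrary finite abelian group is a direct summand of a
stable stem (see Remark \ref{limit}).

Section 2 describes the groups in which our elements are detected. The elements
are constructed in Section 3, where we also prove that they are independent.
Section 4 contains the proofs of the results stated above.

\section{The groups $H^{2,2w}(BP_*)$}

Throughout this section and the next, $p$ is a fixed prime, possibly $2$. Our
reference for the Adams--Novikov spectral sequence is \cite{R}.

\begin{notation}\label{chrom}
Let $BP_*=\Z_{(p)}[v_1,v_2,\ldots]$ with $|v_i|=2(p^i-1)$. For a
$BP_*BP$-comodule $L$, write
$$
H^{s,n}(L)={\rm Ext}^{s,n}_{BP_*BP}(BP_*,L).
$$
Thus $H^{0,n}(L)$ is the group of primitives of degree $n$. Let
$N^1=BP_*/p^{\infty}$, $M^1=v_1^{-1}N^1$ and $N^2=M^1/N^1$. By \cite{MRW},
there are exact sequences of comodules
$$
0\rightarrow BP_*\rightarrow BP_*\otimes\Q\rightarrow N^1\rightarrow0,
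\qquad
0\rightarrow N^1\rightarrow M^1\rightarrow N^2\rightarrow0.
$$
Let $\delta$ and $\delta'$ be their connecting homomorphisms, and let
$$
\eta=\delta\circ\delta':H^{0,2w}(N^2)\rightarrow H^{2,2w}(BP_*).
$$
\end{notation}

We use the following standard facts \cite[Chapters 4 and 5]{R}.\\
(1) $H^{s,n}(BP_*)=0$ if $n$ is odd, or if $s=0$ and $n\not=0$.\\
(2) $H^{s,n}(BP_*\otimes\Q)=0$ for $s>0$.\\
(3) $H^{0,*}(BP_*/p)=\F_p[v_1]$, and hence
$H^{0,*}(v_1^{-1}BP_*/p)=\F_p[v_1^{\pm1}]$.

\begin{lemma}\label{edge}
Let $w\geq2$. Then every element of $\pi^S_{2w-2}$ has Adams--Novikov
filtration at least $2$, and taking its class on the $2$-line defines a
homomorphism
$$
\epsilon:\pi^S_{2w-2}\rightarrow H^{2,2w}(BP_*).
$$
\end{lemma}
\noindent{\em Proof:} By (1), the groups $H^{0,2w-2}(BP_*)$ and
$H^{1,2w-1}(BP_*)$ vanish. This gives the bound on the filtration. The only
differential that could enter $E_r^{2,2w}$ is the $d_2$ starting at
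$H^{0,2w-1}(BP_*)=0$. So $E_{\infty}^{2,2w}$ is a subgroup of $E_2^{2,2w}$.

\medskip
The next lemma is a well-known consequence of the Adams operations. It is the
source of our splitting, so we include the argument.

\begin{lemma}\label{exponent}
Let $w$ be positive and even. Then $p^{a_p(w)}H^{2,2w}(BP_*)=0$.
\end{lemma}
\noindent{\em Proof:} Let $l$ be an integer prime to $p$, and let $F$ be the
formal group law of $BP$. The series $l^{-1}[l]_F(x)$ is a strict isomorphism
from $F$ to the $p$-typical law $l^{-1}F(lx,ly)$. It determines a map of ring
spectra $\psi:BP\rightarrow BP$ which is multiplication by $l^i$ on
$\pi_{2i}BP$.

The groups $H^{s,2w}(BP_*)$ are the cohomology of the complex
$$
C^s=\pi_{2w}(BP^{\wedge(s+1)}),
$$
whose differential is the alternating sum of the maps inserting the unit. The
maps $\psi^{\wedge(s+1)}$ form a cochain map $\Psi$. Since $C^s$ is torsion
free, it embeds in the degree $2w$ part of $(BP_*\otimes\Q)^{\otimes(s+1)}$.
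Hence $\Psi$ is multiplication by $l^w$.

For $0\leq i\leq s$, let $h_i:C^{s+1}\rightarrow C^s$ apply $\psi$ to the first
$i+1$ factors and then multiply the factors in positions $i+1$ and $i+2$. As
$\psi$ preserves the unit, $\sum_i(-1)^ih_i$ is a cochain homotopy between
$\Psi$ and the identity. So $l^w-1$ annihilates $H^{s,2w}(BP_*)$.

If $p$ is odd, take $l$ to be a primitive root modulo $p^2$. If $p=2$, take
$l=3$. In both cases $\nu_p(l^w-1)=a_p(w)$, and the group in question is
$p$-local.

\begin{lemma}\label{kernel}
The kernel of $\eta:H^{0,2w}(N^2)\rightarrow H^{2,2w}(BP_*)$ has at most $p$
elements annihilated by $p$.
\end{lemma}
\noindent{\em Proof:} By (2), $\delta$ is an isomorphism from $H^{1,2w}(N^1)$
to $H^{2,2w}(BP_*)$. So the kernel of $\eta$ is the kernel of $\delta'$, which
is a quotient of $G=H^{0,2w}(M^1)$. The group $G$ is $p$-primary torsion. Its
elements annihilated by $p$ form the group $H^{0,2w}(v_1^{-1}BP_*/p)$, which
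has order at most $p$ by (3). Therefore $G$ is cyclic or isomorphic to
$\Z/p^{\infty}$, and so is each quotient of $G$.

\section{Periodic families}

We now fix an integer $a\geq1$ and construct infinitely many periodic families
of elements annihilated by $p^a$. The result that we need about them is
Proposition \ref{independent}.

\begin{notation}\label{V}
Let $M$ be the Moore spectrum $S^0\cup_{p^a}e^1$. Put
$$
d=d(p,a)=\left\{\begin{array}{ll}
(p-1)p^{a-1}&\mbox{if $p$ is odd,}\\
\max(4,2^{a-2})&\mbox{if $p=2$.}
\end{array}\right.
$$
Fix a map $\alpha:\Sigma^{2d}M\rightarrow M$ which induces an isomorphism in
complex $K$-theory. For a positive multiple $j$ of $d$, let $V_j$ be the
cofibre of the iterate
$$
\alpha^{j/d}:\Sigma^{2j}M\rightarrow M.
$$
Let $\iota:S^0\rightarrow V_j$ be the inclusion of the bottom cell, and let $q$
be the composite of the pinch maps
$V_j\rightarrow\Sigma^{2j+1}M\rightarrow S^{2j+2}$.
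\end{notation}

The map $\alpha$ is the Adams map. For its existence in this degree, see
\cite{A}, \cite{CK} and the survey \cite{D}.

\begin{lemma}\label{homology}
The map $\alpha^{j/d}$ induces on $BP_*M=BP_*/p^a$ multiplication by a
primitive element $f_j$, where
$$
f_j\equiv c_jv_1^{j/(p-1)}\pmod p,\qquad c_j\in\F_p^{\times}.
$$
The element $f_j$ is not a zero divisor, $BP_*V_j=BP_*/(p^a,f_j)$, and $V_j$
has type $2$.
\end{lemma}
\noindent{\em Proof:} A comodule endomorphism of $BP_*/p^a$ is multiplication
by a primitive. By (3), this primitive reduces modulo $p$ to a scalar multiple
of $v_1^{j/(p-1)}$. If the scalar were zero, $\alpha$ would be nilpotent on
$BP_*M$. Its telescope would then be $BP$-acyclic and hence $K(1)$-acyclic,
which is impossible because $\alpha$ is a $K(1)$-equivalence and
$K(1)_*M\not=0$.

Multiplication by $f_j$ is injective on each layer of the $p$-adic filtration
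of $BP_*/p^a$. So it is injective, and this determines $BP_*V_j$. The spectrum
$V_j$ is rationally trivial and $K(1)$-acyclic. Its Johnson--Wilson homology
$E(2)_*V_j=E(2)_*/(p^a,f_j)$ is not zero. Since $E(2)$ has the Bousfield class
of $K(0)\vee K(1)\vee K(2)$, we get $K(2)_*V_j\not=0$.

\medskip
The periodicity theorem \cite[Theorem 9]{HS} implies that a finite spectrum of
type $2$ has a self-map of positive even degree which induces an isomorphism in
$K(2)$-homology. For each $j$ we fix such a map
$$
g_j:\Sigma^{2e_j}V_j\rightarrow V_j,\qquad e_j\geq1.
$$
Nothing about the size of $e_j$ will be used. On $BP_*V_j$, the map $g_j$ is
multiplication by a primitive element $y_j$.

\begin{lemma}\label{unit}
For every $u\geq1$, the image of $y_j^u$ in $BP_*/(p,v_1)$ is not zero.
\end{lemma}
\noindent{\em Proof:} As $BP_*/(p,v_1)$ is a domain, we may take $u=1$. By
Lemma \ref{homology}, the ideal $(p,v_1)$ is nilpotent in $BP_*/(p^a,f_j)$. If
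it contained $y_j$, the telescope of $g_j$ would be $BP$-acyclic and hence
$K(2)$-acyclic. But the $K(2)$-homology of this telescope is
$K(2)_*V_j\not=0$.

\medskip
Multiplication by $f_j$ is a comodule automorphism of $v_1^{-1}BP_*/p^a$, which
is identified with the $p^a$-torsion of $M^1$. So $z\mapsto z/(p^af_j)$ is a
map of comodules $BP_*/p^a\rightarrow M^1$ of degree $-2j$. It induces a map
$BP_*/(p^a,f_j)\rightarrow N^2$.

\begin{definition}\label{elements}
Let $w\geq2$ with $w\equiv-j\pmod{e_j}$, and write $w+j=ue_j$. The element
$b_j(w)\in\pi^S_{2w-2}$ is the composite
$$
S^{2ue_j}\stackrel{\iota}{\longrightarrow}\Sigma^{2ue_j}V_j
\stackrel{g_j^u}{\longrightarrow}V_j\stackrel{q}{\longrightarrow}S^{2j+2},
$$
and the element $x_j(w)\in H^{0,2w}(N^2)$ is $y_j^u/(p^af_j)$.
\end{definition}

\begin{lemma}\label{detect}
We have $p^ab_j(w)=0$ and $\epsilon(b_j(w))=\pm\eta(x_j(w))$.
\end{lemma}
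\noindent{\em Proof:} The first identity holds because $p^a\iota=0$.

For the second we use the geometric boundary theorem \cite{JMWZ},
\cite[Theorem 2.3.4]{R}. It concerns a cofibre sequence of finite spectra whose
boundary map $h$ is zero in $BP$-homology. If a homotopy class $z$ of
filtration at least $s$ is represented by $\bar z$ on the $s$-line, then $hz$
has filtration at least $s+1$ and is represented, up to sign, by the image of
$\bar z$ under the connecting homomorphism.

The class $g_j^u\iota$ is represented by $y_j^u$ on the $0$-line. By Lemma
\ref{homology}, both pinch maps in $q$ are zero in $BP$-homology. The
associated exact sequences are
$$
0\rightarrow BP_*/p^a\stackrel{f_j}{\longrightarrow}BP_*/p^a
\rightarrow BP_*/(p^a,f_j)\rightarrow0
$$
and
$$
0\rightarrow BP_*\stackrel{p^a}{\longrightarrow}BP_*\rightarrow BP_*/p^a
\rightarrow0.
$$
The first maps to $N^1\rightarrow M^1\rightarrow N^2$, by $1/p^a$ on the left
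term and by $1/(p^af_j)$ on the other two. The second maps to
$BP_*\rightarrow BP_*\otimes\Q\rightarrow N^1$, by the identity on the left
term and by $1/p^a$ on the other two. By naturality of connecting
homomorphisms, $b_j(w)$ is represented by $\pm\eta(x_j(w))$. This
representative is unique by the proof of Lemma \ref{edge}.

\begin{proposition}\label{independent}
Let $j_0<j_1<\cdots<j_N$ be positive multiples of $d$, and let $w$ be a
positive even integer such that
$$
w\equiv-j_i\pmod{e_{j_i}}\qquad\mbox{for }0\leq i\leq N.
$$
Then some $N$ of the elements $b_{j_i}(w)$ form a basis of a subgroup
$B\cong(\Z/p^a)^N$ of $\pi^S_{2w-2}$. If $a=a_p(w)$, then $B$ is a direct
summand.
\end{proposition}
\noindent{\em Proof:} Since $N^1$ is $p$-divisible, the elements of $N^2$
annihilated by $p$ form the module
$$
(v_1^{-1}BP_*/p)/(BP_*/p).
$$
Let $r_i=j_i/(p-1)$ and $u_i=(w+j_i)/e_{j_i}$. By Lemma \ref{homology}, the
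element $z_i=p^{a-1}x_{j_i}(w)$ of this module is
$$
z_i=c_{j_i}^{-1}\,v_1^{-r_i}\,y_{j_i}^{u_i}.
$$
Thus $v_1^{r_i}z_i=0$, while $v_1^{r_i-1}z_i\not=0$ by Lemma \ref{unit}.
Suppose that $\sum_i\lambda_iz_i=0$ with $\lambda_i\in\F_p$ not all zero, and
let $l$ be the largest index with $\lambda_l\not=0$. Since
$r_0<\cdots<r_N$, multiplication by $v_1^{r_l-1}$ gives
$\lambda_lv_1^{r_l-1}z_l=0$, a contradiction. So $z_0,\ldots,z_N$ are linearly
independent.

By Lemma \ref{kernel}, the elements $\eta(z_i)$ span an $\F_p$-vector space of
dimension at least $N$. Choose a set $I$ of $N$ indices for which they are
independent. By Lemma \ref{detect}, the elements $b_{j_i}(w)$ with $i\in I$
define a homomorphism
$$
\phi:(\Z/p^a)^I\rightarrow\pi^S_{2w-2},
$$
and $\epsilon\circ\phi$ sends $p^{a-1}$ times the $i$-th generator to
$\pm\eta(z_i)$. So $\epsilon\circ\phi$ is injective on the elements annihilated
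by $p$, and therefore injective. Let $B$ be the image of $\phi$.

If $a=a_p(w)$, then $H^{2,2w}(BP_*)$ is a $\Z/p^a$-module by Lemma
\ref{exponent}. A finitely generated free $\Z/p^a$-module is injective. Hence
$\epsilon\circ\phi$ has a left inverse $\rho$, and $\rho\circ\epsilon$ is a
left inverse of $\phi$.

\begin{lemma}\label{desuspend}
For each $j$ there is an integer $n_j$ with the following property. For all
$n\geq n_j$ and all $w$ as in Definition \ref{elements}, the element $b_j(w)$
is the stabilization of an element of $\pi_{n+2w-2}(S^n)$ annihilated by $p^a$.
\end{lemma}
\noindent{\em Proof:} By the Freudenthal theorem, for all large $n$ there is a
finite complex $W$ with $\Sigma^{\infty}W\simeq\Sigma^{n-2j-2}V_j$ on which the
three fixed stable maps are realized by maps of spaces
$$
\iota:S^{n-2j-2}\rightarrow W,\qquad g:\Sigma^{2e_j}W\rightarrow W,\qquad
q:W\rightarrow S^n,
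$$
with $p^a\iota=0$. The composite
$$
q\circ g\circ\Sigma^{2e_j}g\circ\cdots\circ\Sigma^{2(u-1)e_j}g
\circ\Sigma^{2ue_j}\iota
$$
stabilizes to $b_j(w)$. It is the image of $\Sigma^{2ue_j}\iota$ under a
homomorphism of homotopy groups, so $p^a$ annihilates it.

\section{Proofs of Theorems \ref{main} and \ref{split}}

It remains to solve the congruences in Proposition \ref{independent}, at
several primes at once. Their moduli are unknown and need not be coprime, so we
choose the families one at a time.

\begin{lemma}\label{refine}
Let $p$, $a$ and $d=d(p,a)$ be as in Section 3, let $N\geq1$, and let $P$ be a
residue class contained in $d\Z$. Then there are positive multiples
$j_0<\cdots<j_N$ of $d$ and a residue class $P'\subseteq P$ such that
$w\equiv-j_i\pmod{e_{j_i}}$ for all $w\in P'$ and $0\leq i\leq N$.
\end{lemma}
\noindent{\em Proof:} Put $P_0=P$ and $j_{-1}=0$. Suppose that a residue class
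$P_i\subseteq P$ of modulus $D_i$ has been chosen. It contains negative
integers of arbitrarily large absolute value, so there is $j_i>j_{i-1}$ with
$-j_i\in P_i$. This $j_i$ is a multiple of $d$, and so $e_{j_i}$ is defined.
Set
$$
P_{i+1}=-j_i+D_ie_{j_i}\Z.
$$
Then $P_{i+1}\subseteq P_i$, and each $w\in P_{i+1}$ satisfies the $i$-th
congruence. Take $P'=P_{N+1}$.

\medskip
\noindent{\em Proof of Theorem \ref{split}:} Let $m=m(4k)$ and
$$
P=4k+4km\Z.
$$
Let $p$ be a prime dividing $m$, and put $a=a_p(4k)$. If $p$ is odd, then
$p-1$ divides $4k$ and $d(p,a)=(p-1)p^{\nu_p(4k)}$. If $p=2$, then $a\geq4$ and
$d(2,a)=2^{\nu_2(4k)}$. In both cases $d(p,a)$ divides $4k$, so
$P\subseteq d(p,a)\Z$. Each $w\in P$ is $4k$ times an integer prime to $m$.
Hence $a_p(w)=a$ for every positive $w\in P$.

Apply Lemma \ref{refine} to the primes dividing $m$ in turn, starting with $P$
and each time using the residue class produced at the preceding step. Let $P'$
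be the last class obtained, and let $w\in P'$ be positive. For each $p$
dividing $m$, Proposition \ref{independent} gives a direct summand
$$
B_p\cong(\Z/p^{a_p(4k)})^N
$$
of $\pi^S_{2w-2}$. These lie in different primary components, so their sum
$B\cong(\Z/m)^N$ is a direct summand. The integers $t=2w-2$ with $w\in P'$ form
a residue class, and $t\equiv6\pmod8$ because $4$ divides $w$.

Only finitely many spectra $V_j$ have been used, and they do not depend on $w$.
Let $n_0$ be the largest of the corresponding integers $n_j$ in Lemma
\ref{desuspend}. For $n\geq n_0$, that lemma lifts the basis of each $B_p$ to
elements of $\pi_{n+t}(S^n)$ annihilated by $p^{a_p(4k)}$. So the inclusion of
$B$ lifts to a homomorphism $B\rightarrow\pi_{n+t}(S^n)$. Stabilization
followed by the retraction onto $B$ is a left inverse of this homomorphism.

\medskip
\noindent{\em Proof of Theorem \ref{main}:} Suppose that $A$ has exponent $E$
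and is a sum of $N\geq1$ cyclic groups. Let $k$ be the product of $E$ and the
integers $p-1$, where $p$ runs over the primes dividing $E$. Then $E$ divides
$m(4k)$, so $A$ embeds in $(\Z/m(4k))^N$. Now apply Theorem \ref{split}.

\medskip
\noindent{\em Proof of Corollary \ref{exotic}:} Let $t\equiv6\pmod8$ be
positive. Then $\pi_t(SO)=0$ and $bP_{t+1}=0$. By Kervaire and Milnor
\cite{KM}, $\Theta_t$ is the kernel of the Kervaire invariant
$\pi_t^S\rightarrow\Z/2$. By Browder \cite{Br}, this invariant is zero unless
$t+2$ is a power of $2$. By Cerf \cite{C},
$\pi_0{\rm Diff}^+(S^{t-1})\cong\Theta_t$ for $t\geq6$. So both groups are
isomorphic to $\pi_t^S$ for all positive $t$ in the residue class of Theorem
\ref{main}, apart from a set of density zero.

\begin{example}
For every $N$, the group $(\Z/240)^N$ is a direct summand of infinitely many
stable stems. This is the case $k=1$. Other values of $k$ give $(\Z/p^a)^N$ for
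every odd prime $p$ and $a\geq1$, and $(\Z/2^a)^N$ for every $a\geq4$.
\end{example}

\begin{remark}\label{limit}
The retraction in Proposition \ref{independent} exists because our elements
have the largest order allowed by Lemma \ref{exponent}. For this reason the
cyclic $p$-primary summands that we obtain in one stem all have the same order.
The argument does not give direct summands with an arbitrary mixture of orders.
\end{remark}

\begin{corollary}
Let $X$ be a pointed finite CW-complex. Every finite abelian group embeds in
some stable homotopy group of $X$ if and only if
$\tilde H_*(X;\Q)\not=0$.
\end{corollary}
\noindent{\em Proof:} If $\tilde H_*(X;\Q)=0$, the stable identity map of $X$
has finite order, and this order annihilates $\pi_*^S(X)$. Suppose that
$\tilde H_r(X;\Q)\not=0$. Then $S^r$ is rationally a stable retract of $X$.
Since $X$ is finite, there are stable maps $S^r\rightarrow X\rightarrow S^r$
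whose composite has some degree $c>0$. Given $E$ and $N$, Theorem \ref{main}
provides a subgroup $(\Z/cE)^N$ of some $\pi_t^S$. Its image in
$\pi^S_{t+r}(X)$ is a finite group which maps onto
$c(\Z/cE)^N\cong(\Z/E)^N$. Every quotient of a finite abelian group is
isomorphic to one of its subgroups, so $(\Z/E)^N$ embeds in $\pi^S_{t+r}(X)$.

\end{document}
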